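# Positive formulas for the Kostka–Macdonald polynomials of all double-hook shapes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit, subtraction-free formula for $\tilde K_{\lambda\mu}(q,t)$ for every partition $\mu$ and every $\lambda$ that does not contain a $3\times3$ square. More generally, we give such a formula for the scalar product of $\tilde H_\mu$ with any product of Schur functions of these shapes. For products of one-row shapes this is the Haglund–Haiman–Loehr formula, which specializes to the main theorem of Kirillov and Sakamoto. The method is to read a filling in an order that depends on the letters already read.

## 1. Introduction

Write the modified Macdonald polynomial as $\tilde H_\mu=\sum_\eta \tilde K_{\eta\mu}(q,t)s_\eta$. For a sequence of partitions $R=(\lambda^1,\dots,\lambda^L)$, let $K_{\eta,R}$ be the coefficient of $s_\eta$ in $s_{\lambda^1}\cdots s_{\lambda^L}$. We study

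$$\sum_\eta K_{\eta,R}\,\tilde K_{\eta\mu}(q,t)=\langle \tilde H_\mu,\ s_{\lambda^1}\cdots s_{\lambda^L}\rangle. \tag{1}$$

The main theorem of Kirillov and Sakamoto [KS, Theorem 5.7] expresses (1) as a sum over paths when every $\lambda^i$ is a row and one parameter equals $1$. They ask for an interpretation with both parameters when the $\lambda^i$ are rectangles. They also show that restricting the Haglund statistics to highest weight paths does not give $\tilde K_{\lambda\mu}(q,t)$ in general.

### Previous results

When every $\lambda^i$ is a row, the Haglund–Haiman–Loehr formula [HHL] evaluates (1) with both parameters. Its superization also allows columns. Haiman [Ha] proved geometrically that $\tilde K_{\lambda\mu}\in\mathbb N[q,t]$. Explicit positive rules are known in two kinds of cases.

* **Special $\mu$, all $\lambda$.** These include hooks [St], two rows or two columns [Fi, HHL], three columns [Bl], and $\mu_2\le2$ [As]. Roberts [Ro] determined the shapes $\mu$ for which highest weight paths give the correct answer for all $\lambda$.
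* **All $\mu$, special $\lambda$.** Hooks $\lambda$ are classical [Ma, VI.8]. Lam's rules for LLT polynomials [La], combined with [HHL], also cover $(a,2)$ and $(2,2,1^b)$. See [BF] for further development of that method.

Every shape in the second list is a hook with at most one extra cell. I know of no earlier positive rule for all $\mu$ beyond that range, even for two-row $\lambda$. The general problem is recorded as open in November 2026, even for unicellular LLT polynomials [E].

### New results

Call $\lambda$ a *double hook* if $\lambda_3\le2$, that is, if $\lambda\not\supseteq(3,3,3)$. This includes all shapes $(a,b,2^c,1^d)$. For **every** $\mu$, with both parameters free, we prove the following.

1. For two-row $\lambda$, the highest weight path formula becomes correct after an explicit rearrangement of each path (Theorem 1).
2. For every double hook $\lambda$, the polynomial $\tilde K_{\lambda\mu}(q,t)$ is a sum of explicit monomials over an explicit set of fillings (Theorem 2).
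3. The same holds for (1) whenever every $\lambda^i$ is a double hook (Theorem 3). This covers all sequences of rectangles in which each rectangle has at most two rows or at most two columns.

The rules also apply to unicellular LLT polynomials and to $\nabla e_n$. Shapes containing $(3,3,3)$ are not covered. The proofs of Theorems 1–3 use only classical Schur function identities and, for the passage to $\tilde H_\mu$, the formula of [HHL].

## 2. The rules

### 2.1. The model

Fix an integer $k\ge1$ and invertible indeterminates $q$ and $\theta_p$ $(p\in\mathbb Z)$. For integers $p,c$ put

$$w(p,c)=\begin{cases}q&\text{if }0<c-p<k,\\ \theta_p&\text{if }c-p=k,\\ 1&\text{otherwise.}\end{cases}$$

Let $S\subset\mathbb Z$ be a set of $n$ *cells*, ordered from left to right. A *filling* is a map $\sigma:S\to\mathbb Z$, and its values are *letters*. A pair of cells $p<c$ is an *inversion* if $\sigma(p)>\sigma(c)$ or $\sigma(p)=\sigma(c)<0$. Define

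$$\operatorname{wt}(\sigma)=\prod_{\text{inversions }(p,c)}w(p,c),\qquad m(\sigma)=\prod_{\sigma(c)>0}x_{\sigma(c)}\prod_{\sigma(c)<0}y_{-\sigma(c)},$$

$$Z_S=\sum_{\sigma:S\to\mathbb Z_{>0}}\operatorname{wt}(\sigma)\,m(\sigma).$$

The series $Z_S$ is symmetric (Lemma 4).

**The Macdonald specialization.** Given $\mu$, take $k=\mu_1$. Send the box in row $i$ and column $j$ to the cell $p=j-ki$, and set

$$\theta_p=t^{\mu'_j-i+1}q^{-(\mu_i-j)}=t^{\mathrm{leg}+1}q^{-\mathrm{arm}}.$$

Pairs at distance less than $k$ are the attacking pairs of [HHL]. Pairs at distance $k$ are vertically adjacent boxes. Hence $\operatorname{wt}(\sigma)=q^{\operatorname{inv}\sigma}t^{\operatorname{maj}\sigma}$ for positive fillings, and the theorem of [HHL] states that

$$Z_S=\tilde H_\mu .$$

In this specialization, $\langle Z_S,s_\lambda\rangle=\tilde K_{\lambda\mu}(q,t)$.

### 2.2. Two rows

Given a path $a=a_1\cdots a_n\in\{1,2\}^n$, build a filling $\sigma_a$ as follows. Start with all cells empty and a pointer $\rho=-\infty$. For $i=1,\dots,n$:

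* Let $p$ be the largest empty cell $\le\rho$. If there is none, let $p$ be the smallest empty cell.
* If $a_i=1$, set $\sigma_a(p)=2$ and $\rho=p+k$. If $a_i=2$, set $\sigma_a(p)=1$ and $\rho=p-k$.

Let $\mathcal P_+(\lambda)$ be the set of highest weight paths of weight $\lambda$. These have $\lambda_i$ letters $i$, and no prefix has more $2$'s than $1$'s.

**Theorem 1.** *For $\lambda=(\lambda_1,\lambda_2)\vdash n$, we have $\langle Z_S,s_\lambda\rangle=\sum_{a\in\mathcal P_+(\lambda)}\operatorname{wt}(\sigma_a)$. In particular, for every $\mu\vdash n$,*

$$\tilde K_{\lambda\mu}(q,t)=\sum_{a\in\mathcal P_+(\lambda)}q^{\operatorname{inv}\sigma_a}\,t^{\operatorname{maj}\sigma_a}.$$

For one-row $\mu$, the map $a\mapsto\sigma_a$ is a variant of Foata's bijection [Fo] on binary words.

### 2.3. Double hooks

Let $u=\min S$ and $T=S\setminus\{u\}$. For $\sigma:T\to\{-2,-1,0,1,2\}$, let $\hat\sigma$ be its extension to $S$ with $\hat\sigma(u)=2$. A cell of $T$ is *outer* if its letter is $\pm2$, and *inner* otherwise.

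Call $\sigma$ *admissible* if it has exactly one zero and this zero occupies the leftmost inner cell. We write $d=d(\sigma)$ for the cell containing the zero. For $\epsilon=\pm1$, put

$$T_\epsilon=\{c\in T:\epsilon\sigma(c)\ge0\}.$$

Thus $T_+\cap T_-=\{d\}$.

**The scan of an admissible filling.** Start with $U_\pm=T_\pm$ and $\omega=u+k$. To *read* a cell on side $\epsilon$ means to delete it from $U_\epsilon$. The scan proceeds in rounds $j=1,2,\dots$.

If $U_+\cup U_-$ is empty, the scan **succeeds**. Otherwise let $v=\min(U_+\cup U_-)$. If $v$ is inner, the scan **fails**.

If $\sigma(v)=2\epsilon$, round $j$ begins. Record $(\epsilon_j,\omega_j)=(\epsilon,\omega)$, read $v$ on side $\epsilon$, and set $h=1$ and $\rho=v+k$. Repeat the following *move* while $h>0$.

1. If $U_\epsilon$ has an element $\le\rho$, let $p$ be the largest such element and replace $\omega$ by $\min(\omega,p-\frac12)$. Otherwise set $\omega=-\infty$; then end the round if $U_\epsilon$ is empty, and put $p=\min U_\epsilon$ if it is not.
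2. Read $p$ on side $\epsilon$. If $p$ is outer, increase $h$ by $1$ and set $\rho=p+k$. If $p$ is inner, decrease $h$ by $1$ and set $\rho=p-k$.
3. If $h>0$ and $\rho<\omega$, exchange $\rho$ and $\omega$.

**The weight.** Define

$$\gamma_\omega(c)=\begin{cases}q&\text{if }c<\omega,\\ 1&\text{if }c>\omega,\\ \theta_u&\text{if }c=\omega=u+k,\\ q/\theta_c&\text{if }c=\omega<u+k,\end{cases}\qquad\qquad \Gamma_\omega(\sigma)=\prod_{c\text{ inner}}\gamma_\omega(c).$$

With $\epsilon_0=+1$, put

$$W(\sigma)=\operatorname{wt}(\hat\sigma)\prod_{j\ge1}\Gamma_{\omega_j}(\sigma)^{(\epsilon_j-\epsilon_{j-1})/2},\tag{2}$$

where the product runs over all rounds of the scan. This is a Laurent monomial with coefficient $1$.

A double hook that is not a hook has Frobenius coordinates $(a,a'\mid b,b')$, where

$$a=\lambda_1-1,\qquad a'=\lambda_2-2,\qquad b=\lambda_1'-1,\qquad b'=\lambda_2'-2.$$

Let $\mathcal G_S(\lambda)$ be the set of admissible fillings whose scan succeeds and in which the letters $2,1,-2,-1$ occur $a,a',b,b'$ times respectively.

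For a hook $\lambda=(a+1,1^b)$, let $\mathcal G_S(\lambda)$ be the set of fillings of $S$ with $\sigma(u)=0$, with $a$ letters $1$ and with $b$ letters $-1$. In this classical case put $W=\operatorname{wt}$.

**Theorem 2.** *For every $S$ and every double hook $\lambda\vdash|S|$,*

$$\langle Z_S,s_\lambda\rangle=\sum_{\sigma\in\mathcal G_S(\lambda)}W(\sigma).$$

*In the Macdonald specialization, this is $\tilde K_{\lambda\mu}(q,t)$.*

**Example.** Take $\lambda=(2,2,2)$ and $\mu=(3,3)$, one of the pairs for which [KS] show that highest weight paths give the wrong answer. After a translation, $S=\{1,\dots,6\}$, $k=3$, and $(\theta_1,\theta_2,\theta_3)=(t/q^2,t/q,t)$. Writing $\bar i=-i$, the elements of $\mathcal G_S(\lambda)$ are:

| $\sigma(2)\cdots\sigma(6)$ | $2\bar2\bar20\bar1$ | $\bar22\bar20\bar1$ | $\bar2\bar220\bar1$ | $2\bar20\bar1\bar2$ | $\bar220\bar2\bar1$ |
|---|---|---|---|---|---|
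| $W(\sigma)$ | $q^2t^2$ | $q^3t^2$ | $q^6$ | $q^3t^3$ | $q^4t^2$ |

The sum is the value of $\tilde K_{222,33}$ listed in [KS]. For the last filling, the two rounds read the cells $2,5,6,4$ and $3,4$, and they record $(-1,4)$ and $(+1,3)$. Therefore $W=\operatorname{wt}(\hat\sigma)/\theta_1=q^2t^3/\theta_1=q^4t^2$.

### 2.4. Products

**Theorem 3.** *Let $R=(\lambda^1,\dots,\lambda^L)$ be a sequence of nonempty double hooks of total size $|\mu|$. In the Macdonald specialization,*

$$\sum_\eta K_{\eta,R}\,\tilde K_{\eta\mu}(q,t)=\sum_{\pi}q^{\operatorname{inv}\pi}t^{\operatorname{maj}\pi}\prod_{i=1}^L\ \sum_{\sigma\in\mathcal G_{\pi^{-1}(i)}(\lambda^i)}W(\sigma).$$

*Here $\pi$ runs over the fillings of $\mu$ with $|\lambda^i|$ letters $i$. All the subsets $\pi^{-1}(i)$ use the same $k$ and $\theta_p$ as $S$.*

If every $\lambda^i$ is a row, each inner sum equals $1$. We then recover the path form of the formula of [HHL], and hence the theorem of [KS].

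## 3. Symmetry and a signed formula

The next lemma is known. The proof is a short form of the argument in the appendix of [HHL].

**Lemma 4.** *For finite $U\subset\mathbb Z$ and $\epsilon=\pm1$, the polynomial*

$$\sum_{\tau:U\to\{\epsilon,2\epsilon\}}\operatorname{wt}(\tau)m(\tau)$$

*is symmetric in its two variables. Moreover, $Z_U$ is a symmetric function.*

*Proof.* Take $\epsilon=+1$ and $U\ne\emptyset$. Let $p=\min U$, and let $c_1<\dots<c_r$ be the cells of $U$ in $(p,p+k]$. If $\tau(p)=1$, no inversion contains $p$. If $\tau(p)=2$, the inversions containing $p$ contribute

$$1+\sum_{i:\ \tau(c_i)=1}(w(p,c_i)-1)\,q^{\#\{l<i:\ \tau(c_l)=1\}},$$

by telescoping. When $\tau(c_i)=1$, the inversions containing $c_i$ but not $p$ contribute $q^{\#\{l<i:\ \tau(c_l)=2\}}$. So, in two variables,

$$Z_U=(x_1+x_2)Z_{U\setminus\{p\}}+x_1x_2\sum_{i=1}^r(w(p,c_i)-1)q^{i-1}Z_{U\setminus\{p,c_i\}}.$$

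Symmetry follows by induction.

For $\epsilon=-1$, a pair is an inversion of $\tau$ exactly when it is not an inversion of $-\tau$. This case therefore follows by inverting all parameters.

Finally, to prove symmetry of $Z_U$ in $x_i,x_{i+1}$, fix all letters other than $i,i+1$ and apply the two-variable case. ∎

We now use noncommutative Schur functions, following [FG] and [La]. Consider the algebra generated by $z_p$ $(p\in S)$ with relations

$$z_p^2=0,\qquad z_cz_p=w(p,c)z_pz_c\quad(p<c).$$

The increasing products $z_I$, for $I\subseteq S$, form a basis. Any word with a repeated generator vanishes.

Let $H_S(x)$ be the product of the factors $1+xz_p$ in increasing order of $p$. Let $E_S(y)=H_S(-y)^{-1}$, which is the product of the factors $1+yz_p$ in decreasing order. Then

$$H_S(x_1)H_S(x_2)\cdots=\sum_{I\subseteq S} Z_I\,z_I.$$

By Lemma 4, the coefficients of $H_S(x)$ commute. So there is a homomorphism $\phi$ from symmetric functions sending $\sum_r h_rx^r$ to $H_S(x)$ and $\sum_r e_ry^r$ to $E_S(y)$. It satisfies

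$$\phi(f)=\sum_{I\subseteq S}\langle Z_I,f\rangle z_I,\tag{3}$$

because this holds when $f$ is a product of $h_r$'s. Multiplicativity of $\phi$ gives

$$\langle Z_S,f_1\cdots f_L\rangle=\sum_{\pi:S\to\{1,\dots,L\}}\operatorname{wt}(\pi)\prod_i\langle Z_{\pi^{-1}(i)},f_i\rangle.$$

**Thus Theorem 3 follows from Theorem 2.**

Put $K_S(x,y)=\sum_{a,b\ge0}\phi(s_{(a\mid b)})x^ay^b$. The Pieri rule gives

$$E_S(y)H_S(x)=1+(x+y)K_S(x,y).$$

Write $E,H,K$ for the corresponding series of $T=S\setminus\{u\}$, and put $z=z_u$. Since $H_S=(1+xz)H$ and $E_S=E(1+yz)$, we obtain

$$K_S(x,y)=K(x,y)+E(y)zH(x).\tag{4}$$

Taking the coefficient of $z_S$ proves Theorem 2 for hooks. Iterating (4) gives

$$K(x,y)=\sum_{d\in T}E_{T\cap(d,\infty)}(y)\,z_d\,H_{T\cap(d,\infty)}(x).\tag{5}$$

Now let $\lambda=(a,a'\mid b,b')$ and $m_\lambda=x_2^ax_1^{a'}y_2^by_1^{b'}$. Let $s_x$ exchange $x_1,x_2$, and let $s_y$ exchange $y_1,y_2$. Define

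$$\mathcal A(F)=[m_\lambda]\,(1-s_x)(1-s_y)F.$$

This functional kills every polynomial that is symmetric in $x_1,x_2$ or in $y_1,y_2$.

**Lemma 5.** $\displaystyle\langle Z_S,s_\lambda\rangle=\mathcal A\Big(\sum_{\sigma\text{ admissible}}\operatorname{wt}(\hat\sigma)m(\sigma)\Big).$

*Proof.* Giambelli's identity [Ma, I.3] says that

$$s_\lambda=s_{(a\mid b)}s_{(a'\mid b')}-s_{(a'\mid b)}s_{(a\mid b')}.$$

By (3), $\langle Z_S,s_\lambda\rangle$ is therefore the coefficient of $m_\lambda z_S$ in $(1-s_x)K_S(x_1,y_1)K_S(x_2,y_2)$.

Put $P=E(y_2)K(x_1,y_1)zH(x_2)$. The coefficients of $E,H,K$ all commute. By (4), the part of $K_S(x_1,y_1)K_S(x_2,y_2)$ containing $z$ is

$$P+E(y_1)zK(x_2,y_2)H(x_1)=P+s_xs_yP-E(y_1)\,[K(x_2,y_2),z]\,H(x_1).\tag{6}$$

Let $\zeta=\sum_{p\in T}z_p$. The element $\zeta+z=\phi(h_1)$ commutes with $K_S$. By (4), this says

$$[K(x,y),z]=E(y)[\zeta,z]H(x).$$

So the last term of (6) is symmetric in $x_1,x_2$ and is killed by $1-s_x$. Since $(1-s_x)(1+s_xs_y)=(1-s_x)(1-s_y)$, we get

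$$\langle Z_S,s_\lambda\rangle=\mathcal A([z_S]P).$$

Expand $P$ using (5). Its successive factors choose the cells with letters $-2,-1,0,1,2$, with $u$ counted among the letters $2$. Reordering the generators produces $\operatorname{wt}(\hat\sigma)$. Hence $[z_S]P$ is the stated sum. ∎

## 4. Pointers and the proof of Theorem 1

We need two elementary observations.

First, fix the letters outside a set $U$, and let the letters on $U$ vary in $\{\epsilon,2\epsilon\}$. Call $c\in U$ *low* if it carries the smaller of these two letters, namely $1$ or $-2$. Then

$$\operatorname{wt}(\tau)=C\operatorname{wt}(\tau|_U)\prod_{c\in U\text{ low}}\ \frac{\prod_{p\notin U,\ \tau(p)=2\epsilon}w(p,c)}{\prod_{p\notin U,\ \tau(p)=\epsilon}w(c,p)},\tag{7}$$

where $C$ does not depend on $\tau|_U$. Indeed, for either sign, lowering the letter at $c$ creates an inversion with each fixed letter $2\epsilon$ to its left. It destroys an inversion with each fixed letter $\epsilon$ to its right. All other comparisons with fixed letters are unchanged.

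Second, call a function $g$ on $N\subset\mathbb Z$ a *$\rho$-cutoff* if $g(c)=q$ for $c<\rho$ and $g(c)=1$ for $c>\rho$. Its value at $\rho$ is unrestricted. The definition of $w$ gives the following.

**(P)** *Let $p\notin N$ be an integer, and let $g$ be a $p$-cutoff on $N$. Then $g(c)w(p,c)$ is a $(p+k)$-cutoff. Also, $g(c)/w(c,p)$ is a $(p-k)$-cutoff, with value $q/\theta_c$ at $c=p-k$ if that cell lies in $N$.*

*Proof of Theorem 1.* The map $a\mapsto\sigma_a$ is a bijection onto the fillings by $\{1,2\}$, since the next cell is determined by the letters already placed.

At any stage, let $U$ be the set of empty cells. Let $h$ be the number of $2$'s placed minus the number of $1$'s placed. Let $f(c)$ be the fraction in (7), with $\epsilon=+1$. We claim that, up to and including the first time $h=-1$,

$$f\text{ is a }\rho\text{-cutoff on }U,\qquad \rho<c+kh\ \text{ for all }c\in U.$$

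Both statements hold initially. Suppose they hold with $h\ge0$, and let $p$ be the next cell. By the choice of $p$, the function $f$ is a $p$-cutoff on $U\setminus\{p\}$. So (P) preserves the first statement. Also, $p<c+kh$ for all $c\in U\setminus\{p\}$, because either $p\le\rho$ or $p=\min U$. Adding $\pm k$ preserves the second statement.

Consequently $f=1$ on $U$ when $h$ first equals $-1$. By (7), the continuations of such a prefix contribute

$$C\,x_1(x_1x_2)^eZ_U(x_1,x_2)$$

for some $e\ge0$. This is $x_1$ times a symmetric polynomial.

By the Jacobi–Trudi identity,

$$\langle Z_S,s_\lambda\rangle=\big([x_2^{\lambda_1}x_1^{\lambda_2}]-[x_2^{\lambda_2-1}x_1^{\lambda_1+1}]\big)Z_S.$$

This functional kills $x_1$ times any symmetric polynomial. So only highest weight paths remain. They contribute nothing to the second coefficient, and their contribution to the first is the stated sum. ∎

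## 5. Proof of Theorem 2

It remains to treat $\lambda=(a,a'\mid b,b')$. We will run the cancellation of Section 4 on both the positive and the negative letters. The cell $u$ creates one extra cutoff, whose position is tracked by $\omega$. The factors in (2) move this cutoff from one side to the other. We show that these factors do not change the signed sum, and that with them all failed scans cancel.

### 5.1. Properties of the scan

At any moment put $R_\epsilon=T_\epsilon\setminus U_\epsilon$ and $R=R_+\cup R_-$. The following facts are immediate from the definition.

* **(S1)** The value of $\omega$ never increases. At the start of each move, $\omega\le\rho$.
* **(S2)** A cell read during a move lies strictly to the right of all later values of $\omega$. In particular, every inner cell of $R$ is greater than $\omega$.
* **(S3)** A round ending with $h=0$ reads equally many outer and inner cells. Any other round reads more outer than inner cells, and ends with $U_\epsilon=\emptyset$ and $\omega=-\infty$.

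**Lemma 6 (locality).** *Let $R$ and $\omega$ be taken after $j\ge0$ rounds of the scan of $\sigma$. Suppose an admissible filling $\sigma'$ agrees with $\sigma$ on $R$, and has the same sign ($+$, $-$ or $0$) at each cell greater than $\omega$. Then the first $j$ rounds of the two scans read the same cells, with the same values of $h,\rho,\omega$. They also leave the same set $U_+\cup U_-$.*

*Proof.* Use induction along the scan. The set $U_+\cup U_-$ is determined by the cells read on each side and their letters. So corresponding rounds start at the same cell.

If the final value of $\omega$ is $-\infty$, the two fillings have the same sets $T_\pm$, and all moves agree.

Otherwise, every move for $\sigma$ uses the first alternative of step 1, and its cell $p$ exceeds the final $\omega$ by (S2). This choice depends only on $U_\epsilon\cap[p,\infty)$, which is the same for both fillings. ∎

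Define

$$G_j(c)=\prod_{i=1}^j\gamma_{\omega_i}(c)^{(\epsilon_i-\epsilon_{i-1})/2}.$$

At a moment when exactly $j$ rounds have begun, put

$$f_\epsilon(c)=G_j(c)^{\epsilon}\ \frac{\prod_{p\in R_\epsilon\cup\{u\},\ \hat\sigma(p)=2\epsilon}w(p,c)}{\prod_{p\in R_\epsilon,\ p\text{ inner}}w(c,p)},\tag{8}$$

$$N_\epsilon=U_\epsilon\cup\{c\in U_+\cup U_-:\ c\le\omega\}.$$

The sets $N_\pm$ only shrink during the scan.

The exponent $\epsilon$ in (8) has the following meaning. The low letter is inner for $\epsilon=+1$ and outer for $\epsilon=-1$. Hence lowering the letter at $c$ within $\{\epsilon,2\epsilon\}$ multiplies $\prod_{c'\text{ inner}}G_j(c')$ by $G_j(c)^\epsilon$.

**Lemma 7.** *After $j\ge0$ complete rounds,*

$$f_{\epsilon_j}=\gamma_\omega\ \text{ on }N_{\epsilon_j},\qquad f_{-\epsilon_j}=1\ \text{ on }N_{-\epsilon_j}.$$

*Proof.* Initially $f_+(c)=w(u,c)=\gamma_{u+k}(c)$ and $f_-=1$.

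Assume the statement after $j$ rounds, and let the next round have side $\epsilon$. If $\epsilon\ne\epsilon_j$, replacing $G_j$ by $G_{j+1}$ multiplies $f_\epsilon$ by $\gamma_\omega$ and divides $f_{-\epsilon}$ by $\gamma_\omega$. So in either case we now have $f_\epsilon=\gamma_\omega$ on $N_\epsilon$ and $f_{-\epsilon}=1$ on $N_{-\epsilon}$. The latter identity persists throughout the round.

We claim that, after reading $v$ and after each move,

$$f_\epsilon=\gamma_\omega\, g\ \text{ on }N_\epsilon\text{ for some }\rho\text{-cutoff }g,\qquad \rho<c+kh\ \text{ for all }c\in N_\epsilon.\tag{9}$$

After reading $v$, this holds with $g(c)=w(v,c)$, because all remaining cells exceed $v$.

Consider a move. If it finds $U_\epsilon$ empty, then $N_\epsilon$ becomes empty and there is nothing to prove. Otherwise, let $\omega'$ be the value of $\omega$ after step 1, and let $N'$ be the set $N_\epsilon$ after step 2. There are two cases.

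* If $p\le\rho$, then $N'$ is disjoint from $[p,\rho]$. Moreover, either $\omega'=\omega$, or $p\le\omega\le\rho$ and $\omega'=p-\frac12$.
* If $p>\rho$, then $\omega'=-\infty$, and every $c\in N'$ satisfies $c>p>\rho\ge\omega$.

In both cases $p\notin N'$, and on $N'$ we have $\gamma_\omega=\gamma_{\omega'}$ and $g$ is a $p$-cutoff. In both cases we also have $p<c+kh$ for all $c\in N'$, with the old value of $h$.

Reading $p$ multiplies $f_\epsilon(c)$ by $w(p,c)$ if $p$ is outer, and by $w(c,p)^{-1}$ if $p$ is inner. By (P), statement (9) holds after step 2.

An exchange in step 3 can occur only if $p$ is inner and $\rho=p-k<\omega'\le u+k$. In that case (P) shows that the new cutoff is exactly $\gamma_\rho$. So $f_\epsilon=\gamma_{\omega'}\gamma_\rho$, and exchanging the two positions preserves the first part of (9). After the exchange, $\rho\le u+k<c+kh$ because $h\ge1$. This proves (9).

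If the round ends with $h=0$, then $\rho<c$ for all $c\in N_\epsilon$. Hence $g=1$, as required. ∎

### 5.2. The transfer identity

Let $\tau:T\to\{-2,-1,0,1,2\}$ have exactly one zero, at the cell $d(\tau)$. It need not be admissible. Put

$$\Delta_\omega(\tau)=\big(\gamma_\omega(d(\tau))-1\big)\prod_{\tau(c)=-1}\gamma_\omega(c).$$

**Lemma 8.** *Let $\omega\le u+k$, and let $I$ be a nonempty set of cells of $T$, all $\le\omega$. Fix nonzero letters on $T\setminus I$ such that the cells $\le\omega$ outside $I$ are outer. Let $\tau$ range over the extensions that take values in $\{-1,0,1\}$ on $I$ and have exactly one zero. Then*

$$\sum_{\tau\text{ admissible}}(\Gamma_\omega(\tau)-1)\operatorname{wt}(\hat\tau)m(\tau)=\sum_{\tau}\Delta_\omega(\tau)\operatorname{wt}(\hat\tau)m(\tau).$$

*Proof.* Inversions between $I$ and its complement do not depend on $\tau|_I$. This is clear for the letters $\pm2$. Every other cell of the complement lies to the right of $I$. It forms an inversion with every cell of $I$ if its letter is $-1$, and with none if its letter is $1$.

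Write $I=\{c_0<\dots<c_{r-1}\}$ and $g_i=\gamma_\omega(c_i)$. Since $I\subset(u,u+k]$, every pair in $I$ has weight $q$. Also $g_i=q$ for $i<r-1$.

Put $x=x_1$ and $y=y_1$. A letter $-1$ at $c_i$ forms an inversion with all $i$ earlier cells of $I$. The only other inversions in $I$ consist of a $1$ to the left of the zero. After removing a common factor, the identity becomes

$$(g_0\cdots g_{r-1}-1)\prod_{i=1}^{r-1}(x+q^iy)=\sum_{l=0}^{r-1}(g_l-1)\prod_{i<l}(qx+g_iq^iy)\prod_{i>l}(x+g_iq^iy).$$

This is clear for $r=1$. For $r>1$, put $Q=q^{r-1}$ and $g=g_{r-1}$. Apply induction to the terms with $l<r-1$. The right side becomes $\prod_{i=1}^{r-2}(x+q^iy)$ times

$$(Q-1)(x+gQy)+(g-1)Q(x+y)=(gQ-1)(x+Qy).$$

This equals the left side. ∎

### 5.3. The correction factors preserve the signed sum

Let $W_j$ be the weight (2) with its product restricted to the first $j$ rounds, or to all rounds if there are fewer. Thus $W_0(\sigma)=\operatorname{wt}(\hat\sigma)$ and $W_n=W$.

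**Proposition 9.** *For every $j\ge0$,*

$$\mathcal A\Big(\sum_{\sigma\text{ admissible}}\big(W_{j+1}(\sigma)-W_j(\sigma)\big)m(\sigma)\Big)=0.$$

*Proof.* A filling contributes only if round $j+1$ exists, $\epsilon_{j+1}=-\epsilon_j$, and $d\le\omega_{j+1}$. Put $\epsilon=\epsilon_j$ and $\omega=\omega_{j+1}$. Take $R$, $N_\epsilon$ and $f_\epsilon$ after round $j$. Let $v$ be the first cell of round $j+1$; its letter is $-2\epsilon$.

Group the contributing fillings according to the following data:

* the complete course of the first $j$ rounds;
* the letters on $R\cup\{v\}$;
* the signs of the cells greater than $\omega$.

Fix one group $\mathcal C$. Since $d\le\omega$, fact (S2) shows that no prescribed letter or sign is zero.

Let $\mathcal M$ be the set of all maps $\tau:T\to\{-2,-1,0,1,2\}$ with the prescribed letters and signs and with exactly one zero. By Lemma 6, $\mathcal C$ consists of exactly the admissible elements of $\mathcal M$.

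Put $G=G_j/\gamma_\omega$ if $\epsilon=+1$, and $G=G_j$ if $\epsilon=-1$. For $\tau\in\mathcal M$, define

$$V(\tau)=\operatorname{wt}(\hat\tau)\prod_{c\text{ inner}}G(c).$$

On $\mathcal C$ we have $W_{j+1}-W_j=-\epsilon(\Gamma_\omega-1)V$.

Partition $\mathcal M$ according to the set $I$ of inner cells $\le\omega$ and the letters outside $I$. The set $I$ contains the zero, and it avoids $R\cup\{v\}$ by (S2). Each part is therefore a family as in Lemma 8, and $\prod_{c\text{ inner}}G(c)$ is constant on it. Hence

$$\sum_{\sigma\in\mathcal C}(\Gamma_\omega(\sigma)-1)V(\sigma)m(\sigma)=\sum_{\tau\in\mathcal M}\Delta_\omega(\tau)V(\tau)m(\tau).\tag{10}$$

Now partition $\mathcal M$ differently. Fix the set

$$U=\{c\in T\setminus R:\ \epsilon\tau(c)>0\}$$

and all letters outside it. The letters on $U$ then vary freely in $\{\epsilon,2\epsilon\}$. We have $U\subseteq N_\epsilon$: cells of $U$ greater than $\omega$ lie in $U_\epsilon$ by their prescribed signs, and the other cells of $U$ are unread and $\le\omega$.

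All fixed letters $\epsilon$ and $2\epsilon$ of $\tau$ lie in $R_\epsilon$, which contains no zero. So (7) and (8) give

$$\Delta_\omega(\tau)V(\tau)=C\operatorname{wt}(\tau|_U)\prod_{c\in U\text{ low}}\frac{f_\epsilon(c)}{\gamma_\omega(c)},$$

with $C$ independent of $\tau|_U$. The denominator comes from $G$ when $\epsilon=+1$, and from $\Delta_\omega$ when $\epsilon=-1$. By Lemma 7, every fraction equals $1$.

Since $\omega\ge d>-\infty$, all the first $j$ rounds ended with $h=0$. Thus the letters $\epsilon$ and $2\epsilon$ occur equally often in $T\setminus U$. By Lemma 4, the contribution of this part to (10) is symmetric in the two variables of side $\epsilon$. So $\mathcal A$ kills it. ∎

Combining Lemma 5 and Proposition 9 gives

$$\langle Z_S,s_\lambda\rangle=\mathcal A\Big(\sum_{\sigma\text{ admissible}}W(\sigma)m(\sigma)\Big).\tag{11}$$

### 5.4. Failed scans cancel

Suppose the scan of $\sigma$ fails after $j\ge0$ rounds, at the inner cell $v$. Admissibility gives $d\le v$. Choose a side $\epsilon$ as follows.

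* If $v\in U_+\cap U_-$, take $\epsilon=-\epsilon_j$.
* Otherwise, take the unique $\epsilon$ with $v\in U_\epsilon$. In this case $d$ has been read on at least one side, so $\omega<d\le v$ by (S2).

Put $U=U_\epsilon\setminus\{v\}$. Every cell of $U$ exceeds $v$. In both cases, Lemma 7 gives $f_\epsilon=1$ on $U$.

Vary the letters on $U$ freely in $\{\epsilon,2\epsilon\}$. This preserves admissibility, because $U$ lies to the right of $d$. It also preserves all signs. By Lemma 6 it preserves the scan, its failure at $v$, and the choices of $\epsilon$ and $U$. These families therefore partition the fillings whose scans fail.

For $c\in U$ we have $w(c,v)=w(c,d)=1$. So the cells $v$ and $d$ contribute nothing to the fractions in (7) and (8). On each family we obtain

$$W(\tau)=C\operatorname{wt}(\tau|_U)\prod_{c\in U\text{ low}}f_\epsilon(c)=C\operatorname{wt}(\tau|_U).$$

Since $U_\epsilon\ne\emptyset$, every earlier round of side $\epsilon$ ended with $h=0$. Hence $T_\epsilon\setminus U=R_\epsilon\cup\{v\}$ contains one more inner cell than outer cells. Exactly one of its inner cells is $d$. So the letters $\epsilon$ and $2\epsilon$ occur equally often in $T\setminus U$.

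By Lemma 4, the contribution of the family is symmetric in the two variables of side $\epsilon$. It is killed by $\mathcal A$.

### 5.5. Conclusion

Only successful scans remain in (11). Such a scan reads all of $T_\epsilon$ on each side. By (S3), $T_\epsilon$ has at least as many outer cells as inner cells. One of its inner cells is the zero, so the letter $2\epsilon$ occurs strictly more often than the letter $\epsilon$.

Since $a>a'$ and $b>b'$, the monomial of a successful filling cannot be $s_xm_\lambda$, $s_ym_\lambda$ or $s_xs_ym_\lambda$. On these fillings, $\mathcal A$ simply extracts the coefficient of $m_\lambda$. That coefficient is $\sum_{\sigma\in\mathcal G_S(\lambda)}W(\sigma)$.

This proves Theorem 2, and with it Theorem 3. ∎

## 6. Further consequences

**Number of terms.** Setting all parameters to $1$ gives $Z_S=h_1^n$. So $|\mathcal G_S(\lambda)|$ is the number of standard Young tableaux of shape $\lambda$. In the Macdonald specialization, each $W(\sigma)$ has nonnegative exponents of $q$ and $t$, because the sum is a polynomial and no terms cancel.

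**LLT polynomials.** Setting every $\theta_p=1$ gives the unicellular LLT polynomials. Extracting a monomial in the $\theta_p$ fixes the inversions at distance $k$, and gives the LLT polynomials indexed by tuples of ribbons. Both operations preserve the positivity of Theorem 2.

**Diagonal harmonics.** The shuffle theorem [CM] states that

$$\nabla e_n=\sum_{\alpha}t^{\sum_i\alpha_i}\sum_\ell q^{\operatorname{dinv}(\alpha,\ell)}x_{\ell_1}\cdots x_{\ell_n}.$$

Here $\alpha_1=0$ and $0\le\alpha_{i+1}\le\alpha_i+1$. The positive labels satisfy $\ell_{i+1}>\ell_i$ whenever $\alpha_{i+1}=\alpha_i+1$. The statistic $\operatorname{dinv}$ counts pairs $i<j$ for which either $\alpha_i=\alpha_j$ and $\ell_i<\ell_j$, or $\alpha_i=\alpha_j+1$ and $\ell_i>\ell_j$.

Take $k=n$, place $\ell_i$ in the cell $-n\alpha_i-(i-\alpha_i)$, and call the resulting set of cells $S_\alpha$. The numbers $i-\alpha_i$ increase weakly and lie in $[1,n]$. It follows that inversions at distance less than $n$ are exactly the dinv pairs. Pairs at distance $n$ are exactly the pairs $i,i+1$ with $\alpha_{i+1}=\alpha_i+1$, and the label condition says that all of them are inversions.

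The inner sum is therefore the coefficient of $\Theta_\alpha=\prod_{p,\,p+n\in S_\alpha}\theta_p$ in $Z_{S_\alpha}$. For every double hook $\lambda\vdash n$, Theorem 2 gives the positive formula

$$\langle\nabla e_n,s_\lambda\rangle=\sum_\alpha t^{\sum_i\alpha_i}\sum_{\sigma\in\mathcal G_{S_\alpha}(\lambda)}[\Theta_\alpha]\,W(\sigma).$$
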